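# Beating Bayes AMP takes linearly many gradient steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study single- and multi-index models with an $m\times n$ Gaussian design and $m\asymp n$. Bayes approximate message passing (AMP) is known to be optimal among first-order methods that run for a fixed number of iterations. We prove that Bayes AMP, started from arbitrarily weak side information, remains optimal among all algorithms that make up to $cn$ adaptive matrix–vector products. The algorithms may be discontinuous and may use unlimited computation. The order $n$ is best possible, since $n$ products read the whole design. We also construct confidence intervals from the iterates of an arbitrary first-order method, valid simultaneously over $o(n)$ iterations.

## 1. Introduction

Han and Xu [HX] ask whether the iterates of gradient descent, on a possibly nonconvex loss, can be used for inference when the sample size is proportional to the dimension $n$. They give a positive answer for short runs. Their error at iteration $t$ is of order $n^{-1/c_t}$, with $c_t\le t^{O(t)}$, and they point to a barrier at $t\asymp\log n$. This is the time a randomly initialized method may need just to find the signal.

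Two questions remain. How accurate can a first-order method become on a long run? Can its iterates still be used for inference?

**Best previous results.**

* Celentano, Montanari and Wu [CMW] and Montanari and Wu [MWu] proved that Bayes AMP is optimal among Lipschitz first-order methods with a *fixed* number of iterations. The first-order hardness results of Troiani et al. [T+] for multi-index models rest on this optimality. The conjecture recorded in [CMW] is that no polynomial-time algorithm beats Bayes AMP with arbitrarily weak side information.
* For general methods, state evolution is known up to $o(\log n)$ iterations, and this can be tight (Reeves [Re], improving on [RV]). Longer horizons are known for particular AMP algorithms [LW, CSX] and for $m\gg n$ [Ha]. Inference from iterates was developed in [BT, HX].
* For unrestricted matrix–vector queries, Simchowitz, El Alaoui and Recht [SER] proved $\Omega(\log n)$ lower bounds for finding a planted eigenvector.
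* In the spiked Wigner model, AMP is optimal among low-degree polynomials [MWe, Li]. Fu, Jones, Sohn and Wein [FJSW] reach degree $o(n)$ under a stability condition. This does not cover long runs, because $t$ polynomial iterations generally have degree exponential in $t$.

**New results.** Theorem 1 extends the optimality of Bayes AMP from $O(1)$ Lipschitz iterations to $cn$ arbitrary products, with no stability condition. It follows that the query complexity of the "hard phase" is $\Theta(n)$. Theorem 3 gives valid inference for $o(n)$ iterations of any first-order method. Theorem 7 extends the lower bound to spiked matrix models.

**Method.** We do not track the trajectory. The likelihood of a $T$-query run is governed by $O(T)$ adaptively generated coefficients. For $T=o(n)$, replacing them by constants costs a factor $e^{o(n)}$. With constant coefficients the coordinates are independent, and beating the Bayes rule has probability $e^{-cn}$. Errors therefore do not accumulate from step to step.

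We use the Gaussian conditioning of [Bo, BM], and we complete innovations by independent Gaussians as in [LW, Re]. Bounding an adaptively tuned likelihood by a finite mixture is an idea from universal coding [Sh].

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, $\preceq$ for the semidefinite order, and $P_V$ for orthogonal projection. Standard concentration and net bounds are as in [Ve].

## 2. Results

### 2.1 Model and algorithms

Fix $r\ge1$ and let $m/n\to\phi\in(0,\infty)$. Let $(\theta_j,S_j)_{j\le n}$ be i.i.d. copies of $(\Theta,S)$, where $\Theta\in\mathbb R^r$ is sub-Gaussian and
$$\mathbb E\,\Theta\Theta^\top=I,\qquad \mathbb E\operatorname{Cov}(\Theta\mid S)\succ0 .$$
The variable $S$ is side information and may be constant. Let $\theta\in\mathbb R^{n\times r}$ have rows $\theta_j$.

The design $A\in\mathbb R^{m\times n}$ is independent of these variables and has i.i.d. $N(0,1/n)$ entries. The labels $Y_i\sim K(\cdot\mid(A\theta)_i)$ are drawn independently from a fixed Markov kernel $K$. Labels and side information lie in standard Borel spaces. We write $(W,Y)$ for a pair with $W\sim N(0,I_r)$ and $Y\sim K(\cdot\mid W)$.

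A **$T$-query algorithm** sees the labels, the side information and a random seed. It makes at most $T$ products $Av$ (right queries) or $A^\top u$ (left queries). Its queries and outputs are arbitrary measurable functions of what it has seen.

A gradient or mini-batch step for any loss $\sum_i\mathsf L((A\mu)_i,Y_i)$ costs two products. Proximal maps, momentum, adaptive step sizes and added noise are free. For a neural network with first-layer width $p$, a step costs $2p$ products.

We consider two access models.

* **(E)** Products are exact, and the mutual information $I(W;Y)$ is finite. This covers every classification model with finitely many labels, including noiseless ones.
* **(P)** The kernel $K$ is arbitrary, and products are taken with $\sqrt{1-\sigma^2}A+\sigma A'$. Here $A'$ is an independent copy of $A$, and $\sigma=\sigma_n\in(0,1)$ is the precision with which the design is stored.

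Some such restriction is necessary. If $Y=A\theta$ and $\theta\in\{\pm1\}^n$, one exact row of $A$ determines $\theta$ almost surely.

**Normal form.** Let $G$ be $\sqrt n$ times the queried matrix. By Gram–Schmidt, we may assume that at time $t$ the algorithm picks $(u_t,v_t)\in\mathbb R^m\times\mathbb R^n$, with at most one of the two nonzero. The nonzero one is a unit vector orthogonal to the earlier queries on its side. Let $U_t,V_t$ be the spans of the queries up to time $t$. The *answer* is
$$P_{V_{t-1}}^\perp G^\top u_t\qquad\text{or}\qquad P_{U_{t-1}}^\perp Gv_t .$$
The rest of the product is determined by earlier answers.

### 2.2 The Bayes AMP benchmark

Let $Z$ denote an independent standard Gaussian. For a square-integrable $\xi\in\mathbb R^r$, a random variable $O$ and $\Lambda\succeq0$, put
$$\Phi_{\xi|O}(\Lambda)=\mathbb E\,\hat\xi\hat\xi^\top,\qquad \hat\xi=\mathbb E[\xi\mid O,\Lambda^{1/2}\xi+Z].$$
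Write $\Phi=\Phi_{\Theta|S}$. For $0\preceq Q\prec I$, split $W=W_1+W_2$ into independent centered Gaussians with covariances $Q$ and $I-Q$, and put
$$\Psi(Q)=\phi\,\mathbb E\,\zeta_Q\zeta_Q^\top,\qquad \zeta_Q=(I-Q)^{-1}\mathbb E[W_2\mid Y,W_1].$$
The state evolution of Bayes AMP is the iteration of $F=\Psi\circ\Phi$ from $0$. These maps are continuous and nondecreasing (Lemma 4).

With extra side information $\sqrt\eta\,\Theta+Z$, the iteration becomes $\Lambda\mapsto\eta I+F(\Lambda)$. Let $\Lambda^\eta$ be its increasing limit from $0$, and assume this limit is finite for some $\eta>0$. Define
$$\Lambda_*=\lim_{\eta\downarrow0}\Lambda^\eta,\qquad Q_*=\Phi(\Lambda_*).$$
For $r=1$, monotonicity gives $\Lambda_*=\inf\{\lambda:F(\lambda)<\lambda\}$. If this set is empty, the benchmark error is zero and there is no lower bound to prove.

A *loss* is a Borel function $\ell:\mathbb R^r\times\mathcal D\to[0,1]$ that is continuous in its second argument, where $\mathcal D$ is a separable metric space. Its Bayes risk is
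$$\mathcal R(\Lambda)=\inf_{d(\cdot)}\mathbb E\,\ell\big(\Theta,d(S,\Lambda^{1/2}\Theta+Z)\big).$$

### 2.3 Optimality for linearly many products

**Theorem 1.** *For every $\varepsilon>0$ and every loss $\ell$ there is $c>0$ with the following property. Suppose $T\le cn$ in model (E), or $T\log(2/\sigma)\le cn$ in model (P). Let a $T$-query algorithm output a subspace $V\subset\mathbb R^n$ with $\dim V\le cn$ and decisions $d_1,\dots,d_n$. Then with probability $1-o(1)$, uniformly over algorithms,*
$$\frac1n\theta^\top P_V\theta\preceq Q_*+\varepsilon I,\qquad \frac1n\sum_{j=1}^n\ell(\theta_j,d_j)\ge\mathcal R(\Lambda_*)-\varepsilon. \tag{1}$$

*Suppose also that, for a fixed $k$, the left queries form at most $k$ uninterrupted blocks. Then (1) holds with $F^{\circ k}(0)$ in place of $\Lambda_*$ and $\Phi(F^{\circ k}(0))$ in place of $Q_*$. In this case $c$ depends also on $k$.*

Taking $V$ to be the column span of an estimate $\hat\theta$ gives
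$$|\hat\theta-\theta|^2/n\ge\operatorname{tr}(I-Q_*)-r\varepsilon-o_P(1).$$
One may also take $V$ to be the span of all iterates. Thus even their best linear combination, chosen with knowledge of $\theta$, does not beat Bayes AMP.

**Sharpness.** Let $r=1$ and consider model (E). By [CMW, Theorem 1], for each fixed $k$ there are first-order methods with $O(k)$ products whose limiting mean squared error is arbitrarily close to $1-\Phi(F^{\circ k}(0))$. Their growth conditions hold after recoding $Y$ and $S$ into $[0,1]$. This gives a dichotomy.

* Any error above $1-Q_*$ is reached with $O(1)$ products, given side information of any strength $\eta>0$. None is needed if $F^{\circ k}(0)\to\Lambda_*$.
* Any error below $1-Q_*$ needs $\Omega(n)$ products, even with side information of small enough strength. If such an error is achievable at all, $n$ products suffice.

For example, take $\Theta$ uniform on $\{\pm1\}$ and $Y=\operatorname{sign}W$. The information-theoretic and AMP thresholds for recovery are $\phi\approx1.249$ and $\phi\approx1.493$ [B+]. Between them, recovery takes $\Theta(n)$ products.

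In noiseless phase retrieval with a Gaussian prior, AMP succeeds above $\phi\approx1.13$ [CSX]. At any polynomial precision, no algorithm with $o(n/\log n)$ products lowers this threshold.

**Corollary 2.** *In the setting of Theorem 1, the following hold.*

*(a) (Weak recovery.) Suppose $S$ is constant, $\mathbb E\Theta=0$ and $\mathbb E[W\mid Y]=0$. Let $J=\mathbb E[WW^\top-I\mid Y]$, and let $\varrho$ be the spectral radius of the map $\Gamma\mapsto\mathbb E[J\Gamma J]$ on symmetric matrices. If $\phi\varrho<1$, then $\Lambda_*=Q_*=0$.*

*(b) (Prediction.) Suppose a predictor uses a new covariate vector only through its projection on $V$. An example is a network of any depth with first-layer width at most $cn$. For any bounded loss and small $\varepsilon$, its test error is at least the Bayes risk of predicting $Y$ from $W_1$ at $Q=Q_*+\varepsilon I$, minus $o_P(1)$.*

*(c) (Debiasing.) Let $r=1$ and let $S$ be constant. Suppose $\theta^{\rm db}$ is computed with $o(n)$ products in model (E), and the empirical law of $(\theta_j,\theta_j^{\rm db})$ converges in probability to the law of $(\Theta,\Theta+\lambda^{-1/2}Z)$. Then $\lambda\le\Lambda_*$.*

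The threshold in (a) is that of [MM, T+]. Part (c) limits how short the confidence intervals from debiased gradient descent can be.

### 2.4 Inference on long runs

Now let $r=1$, let $\theta$ be deterministic with $|\theta|^2=n$, let $K$ be arbitrary, and let products be exact. Put any $T$-query algorithm in normal form. Set
$$p_t=P_{V_{t-1}}^\perp G^\top u_t,\qquad E=\operatorname{span}\{v_t,p_t:t\le T\}.$$
Then $\dim E\le T$. For a pilot vector $x\in\mathbb R^n$, define
$$\beta_s=\frac{\langle p_s,x\rangle}{n-|P_{V_{s-1}}x|^2},\qquad \lambda_t=\sum_{s\le t}\beta_s^2,\qquad \theta_t^{\rm db}=\frac1{\lambda_t}\sum_{s\le t}\beta_s\big(p_s+\beta_sP_{V_{s-1}}x\big).$$
No derivatives of the algorithm appear. The pilot needs to be accurate only on $E$, so we measure its error by $\Delta=|P_E(x-\theta)|/\sqrt n$.

**Theorem 3.** *For $L\ge1$ there is $C=C(L)$ with the following property. Fix $1\le T\le n$ and 1-Lipschitz functions $\psi_1,\dots,\psi_n$. With probability at least $1-3e^{-T}$,*
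$$\Big|\frac1n\sum_{j=1}^n\Big[\psi_j\big(\sqrt{\lambda_t}\,(\theta^{\rm db}_{t,j}-\theta_j)\big)-\mathbb E\psi_j(Z)\Big]\Big|\le C\Big(\sqrt{T/n}+\Delta\Big)$$
*simultaneously for all $x$ with $\Delta\le1/C$ and all $t\le T$ satisfying the observable conditions*
$$1/L\le\lambda_t\le L,\qquad |P_{V_t}x|^2\le(1-1/L)n .$$

*Suppose $f$ is a known bounded function with $\mathbb E[Wf(Y)]>0$. Then $k$ independent validation samples and one extra product give a pilot with $\Delta=O_P(\sqrt{T/k}+n^{-1/2})$, without further knowledge of $K$.*

Take $T\to\infty$ with $T=o(n)$, and use $k=\lceil\sqrt{nT}\rceil=o(n)$ validation samples. Approximating indicators by Lipschitz functions shows that the intervals $\theta^{\rm db}_{t,j}\pm z_{\alpha/2}\lambda_t^{-1/2}$ have average coverage tending to $1-\alpha$. This is uniform over the admissible $t$, so it also holds at data-dependent stopping times. The intervals never lengthen as the run continues.

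## 3. Two lemmas

**Lemma 4.** *The maps $\Phi$ and $\Psi$ are continuous and nondecreasing, and $\Phi\prec I$. The risk $\mathcal R$ is continuous and nonincreasing.*

*Proof.* A Gaussian channel can be simulated from one with a larger $\Lambda$. This gives the monotonicity of $\Phi_{\xi|O}$ and $\mathcal R$. The law of $(\xi,O,\Lambda^{1/2}\xi+Z)$ is continuous in total variation, which gives their continuity after truncating $\xi$. The conditional law of $\Theta$ given $S$ and the channel output is equivalent to its conditional law given $S$. Hence $\Phi\prec I$.

Given $W$, we have $W_1\sim N(QW,Q-Q^2)$. Also $\mathbb E\,WW_1^\top=Q$. Therefore
$$\Psi(Q)=\phi(I-Q)^{-1}\big[\Phi_{W|Y}\big(Q(I-Q)^{-1}\big)-Q\big](I-Q)^{-1}, \tag{2}$$
which is continuous.

For $Q\preceq Q'$, couple the two splittings so that $W_1'-W_1$ is independent of $W_1$. Gaussian regression gives
$$\mathbb E[(I-Q')^{-1}W_2'\mid W,W_1]=(I-Q)^{-1}W_2.$$
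Hence $\zeta_Q=\mathbb E[\zeta_{Q'}\mid Y,W_1]$, and Jensen's inequality gives $\Psi(Q)\preceq\Psi(Q')$. ∎

**Lemma 5.** *Let $(\xi_i,O_i)_{i\le N}$ be i.i.d., with $\xi_i\in\mathbb R^r$ and $\mathbb Ee^{|\xi_1|^2/L^2}\le2$. Put $\hat\xi_i=\mathbb E[\xi_i\mid O_i]$, and let $\xi$ be the matrix with rows $\xi_i$. Let $\Pi$ be an orthogonal projection on $\mathbb R^N$, determined by $(O_i)$ and by variables independent of all the pairs. For $\delta>0$ there is $c=c(\delta,L,r)>0$ such that, if $\operatorname{rank}\Pi\le cN$ and $N\ge1/c$, then*
$$\mathbb P\big(\xi^\top\Pi\xi/N\not\preceq\mathbb E\,\hat\xi_1\hat\xi_1^\top+\delta I\big)\le e^{-cN}.$$

*Proof.* Fix a small $\delta'>0$. Choose $B=B(\delta',L)$ with $\mathbb E|\xi_1|^2\mathbf 1_{|\xi_1|>B}\le\delta'^2/2$. Write $\xi=\hat\xi+D+D'$, where
$$D_i=\xi_i\mathbf 1_{|\xi_i|\le B}-\mathbb E[\xi_i\mathbf 1_{|\xi_i|\le B}\mid O_i].$$
The rows of $\hat\xi$ and of $D'$ are i.i.d. and sub-Gaussian, and $\mathbb E|D_1'|^2\le\delta'^2/2$. By Bernstein's inequality, outside an exponentially small event,
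$$\|\hat\xi^\top\hat\xi/N-\mathbb E\,\hat\xi_1\hat\xi_1^\top\|\le\delta',\qquad |D'|\le\delta'\sqrt N .$$
Given $(O_i)$ and $\Pi$, the $D_i$ are independent, centered and bounded by $2B$. Apply Hoeffding's inequality on a $1/2$-net of the unit sphere in the range of $\Pi$. This gives $|\Pi D|\le\delta'\sqrt N$, except with probability $r\,5^{\operatorname{rank}\Pi}e^{-c'N}$.

On these events, $|\Pi\xi\alpha|\le|\hat\xi\alpha|+2\delta'\sqrt N$ for every unit $\alpha\in\mathbb R^r$. Take $\delta'$ small and then $c$ small. ∎

## 4. The main estimate

Both access models will be reduced to the following model, denoted $\mathbb P_\sigma$. For $\sigma\in(0,1)$, put
$$\kappa=\sqrt{1-\sigma^2},\qquad R=\theta^\top\theta/n,\qquad \vartheta=\kappa\theta/\sqrt n .$$
The algorithm queries a standard Gaussian matrix $G$, and
$$w=G\vartheta+\Xi,\qquad Y_i\sim K(\cdot\mid w_i).$$
Given $(\theta,S,G)$, the rows of $\Xi$ are i.i.d. $N(0,\Sigma)$, where either $\Sigma=\sigma^2I$ or $\Sigma=\sigma^2R$.

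We condition on the seed. We also discard the event $\|R-I\|>1/2$, which has exponentially small probability by Bernstein's inequality. Define
$$a_t=\vartheta^\top v_t,\qquad Q_t=\sum_{s\le t}a_sa_s^\top,\qquad C_t=\kappa^2R+\Sigma-Q_t,$$
$$b_t=\frac\kappa{\sqrt n}\,C_{t-1}^{-1}(w-GP_{V_{t-1}}\vartheta)^\top u_t,\qquad \Lambda_t=\sum_{s\le t}b_sb_s^\top .$$
Then $C_t=\vartheta^\top P_{V_t}^\perp\vartheta+\Sigma\succ0$ and $\|C_0-I\|\le\|R-I\|$. The vectors $a_t,b_t\in\mathbb R^r$ are functions of $(\theta,S,w,Y)$ and the first $t-1$ answers. Set $u_{T+1}=v_{T+1}=0$.

**Proposition 6.** *Fix $\delta>0$, a loss $\ell$, and matrices $0\preceq\bar Q\prec I$ and $\bar\Lambda\succeq0$. Let*
$$\mathcal B_t=\{Q_t\preceq\bar Q,\ \Lambda_t\preceq\bar\Lambda\}.$$
*There are $c>0$ and $n_0$, independent of $\sigma$ and of the algorithm, with the following property. Suppose $n\ge n_0$, $T\le cn$, and there are at most $cn/\log(2/\sigma)$ left queries. Then, with $\mathbb P_\sigma$-probability at least $1-e^{-cn}$, for every $0\le t\le T$ such that $\mathcal B_t$ holds:*

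*(a) $\theta^\top P_{V_{t+1}}\theta/n\preceq\Phi(\bar\Lambda)+\delta I$;*

*(b) $\Lambda_{t+1}\preceq\Psi(\bar Q)+\delta I$;*

*(c) if $t=T$, then $n^{-1}\sum_j\ell(\theta_j,d_j)\ge\mathcal R(\bar\Lambda)-\delta$.*

*Proof.* Put $\tau_0=(1-\|\bar Q\|)/2$, and let $\tau\in(0,\tau_0]$ be chosen later. The letter $L$ denotes constants that depend only on the model, $\bar Q$ and $\bar\Lambda$. They do not depend on $\tau$, $\sigma$ or $t$.

**Step 1. Comparison with an ideal process.** Condition on $(\theta,S,w,Y)$ and the first $t-1$ answers. Write $U,V,C$ for $U_{t-1},V_{t-1},C_{t-1}$, and put $\vartheta'=P_V^\perp\vartheta$ and $\rho=w-GP_V\vartheta$.

Each answer is a linear measurement of the Gaussian pair $(G,\Xi)$, chosen as a function of the past. By induction, the conditional law is the same as if the queries had been fixed in advance. The block $G'=P_U^\perp GP_V^\perp$ is therefore constrained only by
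$$G'\vartheta+P_U^\perp\Xi=P_U^\perp\rho.$$
In an orthonormal basis of $U^\perp$, its rows are independent Gaussians with means $\vartheta'C^{-1}\rho_i$ and covariance $P_V^\perp-\vartheta'C^{-1}\vartheta'^\top$. The next answer thus has law
$$\begin{aligned}
&N\big(P_V^\perp\theta b_t,\ P_V^\perp-\vartheta'C^{-1}\vartheta'^\top\big)&&\text{for a left query},\\
&N\big(P_U^\perp\rho\, C^{-1}a_t,\ (1-a_t^\top C^{-1}a_t)P_U^\perp\big)&&\text{for a right query}.
\end{aligned}$$
On $V^\perp$, the first covariance is at most the identity. Its determinant is $\det\Sigma/\det C\ge(\sigma^2/3)^r$. So the first density is everywhere at most $(2/\sigma)^r$ times the density of $N(P_V^\perp\theta b_t,P_V^\perp)$.

Define an ideal process $\tilde{\mathbb P}$ as follows. Draw $(\theta,S,w,Y)$ as under $\mathbb P_\sigma$, and put $z_0=w$. After the algorithm picks $(u_t,v_t)$, draw fresh standard Gaussian vectors $g_t\in\mathbb R^n$ and $g_t'\in\mathbb R^m$, and set
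$$h_t=\theta b_t+g_t,\qquad x_t=z_{t-1}C_{t-1}^{-1}a_t+e_tg_t',\qquad z_t=z_{t-1}-x_ta_t^\top . \tag{3}$$
Here $e_t^2=1-a_t^\top C_{t-1}^{-1}a_t$ and $b_t=\kappa C_{t-1}^{-1}z_{t-1}^\top u_t/\sqrt n$. Give the algorithm $P_{V_{t-1}}^\perp h_t$ after a left query and $P_{U_{t-1}}^\perp x_t$ after a right query.

As functions of $(\theta,S,w,Y)$ and the answers, $P_U^\perp z_{t-1}$ and $P_U^\perp\rho$ coincide. Hence the coefficients are the same functions in both processes, and right queries have the same transition law. If there are at most $T_{\rm left}$ left queries, then
$$\mathbb P_\sigma(\mathcal E)\le(2/\sigma)^{rT_{\rm left}}\,\tilde{\mathbb P}(\mathcal E) \tag{4}$$
for every event $\mathcal E\subset\{\|R-I\|\le1/2\}$ determined by $(\theta,S,w,Y)$ and the answers.

**Step 2. Bounds on the ideal process.** Put $M_s=z_sC_s^{-1}$ and $q_s=e_sC_s^{-1}a_s$. From (3) and the Sherman–Morrison formula,
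$$M_s=M_{s-1}-g_s'q_s^\top,\qquad q_sq_s^\top=C_s^{-1}-C_{s-1}^{-1}. \tag{5}$$
Let $N$ be the matrix with entries $N_{sj}=\langle u_s,g_j'\rangle\mathbf 1_{s\le j}$. For fixed unit vectors $\alpha,\alpha'$,
$$\alpha^\top N\alpha'=\sum_j\alpha_j'\Big\langle\sum_{s\le j}\alpha_su_s,\ g_j'\Big\rangle .$$
The inner sum has norm at most one and is known before $g_j'$ is drawn. So $\alpha^\top N\alpha'$ is sub-Gaussian with variance proxy one.

Let $\mathcal G$ be the event on which
$$\|R-I\|\le\tau,\qquad \|N\|\le\tau\sqrt n,\qquad |w|,\ \|[g_1\cdots g_T]\|,\ \|[g_1'\cdots g_T']\|\le L\sqrt n .$$
Bernstein's inequality and net bounds give $c_2=c_2(\tau)>0$ such that $\tilde{\mathbb P}(\mathcal G^c)\le e^{-c_2n}$ for $T\le c_2n$ and large $n$.

Fix $t$, and put $H=[h_1\cdots h_t]$ and $X=[x_1\cdots x_t]$. On $\mathcal B_t\cap\mathcal G$ we have $C_s\succeq\tau_0I$ for $s\le t$. By (5), $\sum_{s\le t}|q_s|^2\le L$ and $\max_{s\le t}\|M_s\|\le L\sqrt n$. Then (3) gives
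$$\|\theta\|,\ \|w\|,\ \|H\|,\ \|X\|\le L\sqrt n . \tag{6}$$
For $s\le t+1$, (5) also gives
$$b_s=\frac\kappa{\sqrt n}M_{s-1}^\top u_s=\frac\kappa{\sqrt n}\Big(M_t^\top u_s+\sum_{j\le t}N_{sj}q_j\Big).$$
Consequently, on $\mathcal B_t\cap\mathcal G$,
$$\Lambda_{t+1}\preceq\frac1nM_t^\top P_{U_{t+1}}M_t+L\tau I . \tag{7}$$

**Step 3. Freezing the coefficients.** Let $\omega=(\theta,S,w,Y,H,X)$. Densities are taken with respect to
$$\mathrm{Law}(\theta,S)\otimes dw\,K^{\otimes m}(dY\mid w)\otimes dH\,dX .$$
Let $\gamma$ denote the standard Gaussian density and $\gamma_C$ the $N(0,C)$ density. For $a,b\in\mathbb R^{t\times r}$ and $C\succ a^\top a$, define
$$f(C,a,b;\omega)=\gamma(H-\theta b^\top)\,\gamma(X)\prod_{i\le m}\gamma_{C-a^\top a}\big((w-Xa)_i\big).$$

For constant $(C,a,b)$, this is a probability density under which $w$ has i.i.d. $N(0,C)$ rows. By Gaussian regression, the conditional law of $(h_s,x_s)$ given $(\theta,S,w,Y)$ and the earlier columns is exactly (3), with $C_0=C$ and with $a_s,b_s$ the rows of $a,b$. Thus $f$ equals the density of $w$ times the $t$ transition densities in (3).

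This is an identity between functions of $(C,a,b,\omega)$, so we may substitute the adaptive values. It follows that **$\tilde{\mathbb P}$ has density $f(C_0,a(\omega),b(\omega);\omega)$.**

Up to terms that do not involve $(C,a,b)$,
$$\log f=\operatorname{tr}(b^\top H^\top\theta)-\tfrac12|\theta b^\top|^2-\tfrac m2\log\det(C-a^\top a)-\tfrac12\operatorname{tr}\big[M(C,a)(w-Xa)^\top\big],$$
where $M(C,a)=(w-Xa)(C-a^\top a)^{-1}$. Note that $M_t=M(C_0,a(\omega))$. Let
$$\mathcal K=\{(a,b):a^\top a\preceq\bar Q,\ b^\top b\preceq\bar\Lambda\}.$$
On the convex set $\{\|C-I\|\le\tau_0\}\times\mathcal K$ we have $C-a^\top a\succeq\tau_0I$ and $|a|,|b|\le L$. Under (6), $\log f$ is therefore $Ln$-Lipschitz on this set, and $M$ is $L\sqrt n$-Lipschitz, both in Frobenius norm.

Choose a $\tau$-net $\mathcal N\subset\mathcal K$ with at most $(L/\tau)^{2rT}$ points. On $\mathcal B_t\cap\mathcal G$, some $(a,b)\in\mathcal N$ satisfies
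$$f(C_0,a(\omega),b(\omega);\omega)\le e^{L\tau n}f(I,a,b;\omega),\qquad |M_t-M(I,a)|\le L\tau\sqrt n . \tag{8}$$

Let $\mathbb P_{a,b}$ be the probability measure with density $f(I,a,b;\cdot)$. The algorithm can be run on any $\omega$. Its first $t+1$ queries, and its decisions when $t=T$, are functions of $(S,Y,H,X)$.

Let $\mathcal E_a$ be the set of $\omega$ for which (a) fails, or (c) fails, or
$$\frac1nM(I,a)^\top P_{U_{t+1}}M(I,a)\not\preceq\Psi(\bar Q)+\tfrac\delta2I . \tag{9}$$
If $\tau$ is small in terms of $\delta$, then by (7) and (8) a failure of (b) on $\mathcal B_t\cap\mathcal G$ implies (9) at the net point. Hence
$$\tilde{\mathbb P}\big(\mathcal B_t\cap\mathcal G\cap\{\text{(a), (b) or (c) fails at }t\}\big)\le e^{L\tau n}\sum_{(a,b)\in\mathcal N}\mathbb P_{a,b}(\mathcal E_a). \tag{10}$$

**Step 4. The frozen model.** Write $H_j$ and $X_i$ for rows. Under $\mathbb P_{a,b}$, the triples $(\theta_j,S_j,H_j)$ are i.i.d., the triples $(w_i,Y_i,X_i)$ are i.i.d., and the two families are independent.

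The row $H_j=b\theta_j+N(0,I_t)$ is a Gaussian channel with matrix $b^\top b\preceq\bar\Lambda$. Apply Lemma 5 with $\xi_j=\theta_j$, $O_j=(S_j,H_j)$ and $\Pi=P_{V_{t+1}}$. Since $\Phi(b^\top b)\preceq\Phi(\bar\Lambda)$, a failure of (a) has exponentially small probability.

Next, $w_i$ is the sum of $a^\top X_i$ and an independent $N(0,I-a^\top a)$ vector. The rows of $M(I,a)$ are Gaussian with covariance at most $(I-\bar Q)^{-1}$. Their conditional means given $O_i=(Y_i,X_i)$ are distributed as $\zeta_{a^\top a}$. Since $\Psi(a^\top a)\preceq\Psi(\bar Q)$ and $m/n\to\phi$, Lemma 5 shows that (9) has exponentially small probability.

Finally, given $(S,Y,H,X)$, the $\theta_j$ are independent and the $d_j$ are fixed. The conditional mean of $\ell(\theta_j,d_j)$ is at least $\inf_d\mathbb E[\ell(\theta_j,d)\mid S_j,H_j]$. These infima are i.i.d. in $[0,1]$, with mean $\mathcal R(b^\top b)\ge\mathcal R(\bar\Lambda)$. Two applications of Hoeffding's inequality bound the failure of (c).

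Thus $\mathbb P_{a,b}(\mathcal E_a)\le e^{-c_1n}$ for $T\le c_1n$ and large $n$. The constant $c_1>0$ does not depend on $\tau$, $\sigma$, $t$, $a$ or $b$.

**Step 5. Choice of constants.** By (4) and (10), the total failure probability is at most
$$\mathbb P(\|R-I\|>\tfrac12)+(2/\sigma)^{rT_{\rm left}}\Big[e^{-c_2(\tau)n}+(T+1)(L/\tau)^{2rT}e^{(L\tau-c_1)n}\Big].$$
First choose $\tau$ small enough for Step 3 and so that $L\tau\le c_1/2$. Then choose $c$ small. ∎

## 5. Proof of Theorem 1

**Under $\mathbb P_\sigma$.** Append right queries that span the output subspace $V$. Choose $\eta>0$ so that $\bar\Lambda=\Lambda^\eta$ satisfies
$$\Phi(\bar\Lambda)\preceq Q_*+\tfrac\varepsilon2I,\qquad \mathcal R(\bar\Lambda)\ge\mathcal R(\Lambda_*)-\tfrac\varepsilon2 .$$
By continuity, $\bar\Lambda=\eta I+\Psi(\Phi(\bar\Lambda))$. So for small $\delta\le\varepsilon/2$, the matrix $\bar Q=\Phi(\bar\Lambda)+\delta I$ satisfies
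$$\bar Q\prec I,\qquad \Psi(\bar Q)+\delta I\preceq\bar\Lambda .$$

Work on the event of Proposition 6. The event $\mathcal B_0$ holds trivially. Since $Q_{t+1}=\kappa^2\theta^\top P_{V_{t+1}}\theta/n$, parts (a) and (b) show that $\mathcal B_t$ implies $\mathcal B_{t+1}$. Hence $\mathcal B_T$ holds, and (a) and (c) give (1).

For the statement about $k$ blocks, put
$$\bar\Lambda_0=0,\qquad \bar Q_i=\Phi(\bar\Lambda_i)+\delta I,\qquad \bar\Lambda_{i+1}=\Psi(\bar Q_i)+\delta I .$$
For small $\delta$, these are well defined and nondecreasing for $i\le k$. As $\delta\to0$, $\bar\Lambda_k\to F^{\circ k}(0)$. Apply Proposition 6 to the finitely many pairs $(\bar Q_i,\bar\Lambda_i)$ and $(\bar Q_i,\bar\Lambda_{i+1})$.

Right queries do not change $\Lambda_t$, and left queries do not change $Q_t$. By induction, (a) keeps $(Q_t,\Lambda_t)$ below $(\bar Q_i,\bar\Lambda_i)$ during the right queries that follow $i$ left blocks. Part (b) keeps it below $(\bar Q_i,\bar\Lambda_{i+1})$ during the next left block. We conclude as before.

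In both cases the failure probability is at most $e^{-c_0n}$, with $c_0>0$ **independent of $\sigma$**.

**Model (P).** Here $\sqrt nA=\kappa G+\sigma G''$, where $G''$ is standard Gaussian and independent of $G$. So $w=A\theta$ follows $\mathbb P_\sigma$ with $\Sigma=\sigma^2R$, and the theorem is proved in this model.

**Model (E).** Let $p(w,y)$ be the density of $(W,Y)$ with respect to the product of its marginals. Integrals below are against this product, so $\int p\log p=I(W;Y)<\infty$.

Let $\mathsf T_\kappa p(w,y)=\mathbb E\,p(\kappa w+\sqrt{1-\kappa^2}Z,y)$ be the Ornstein–Uhlenbeck operator. Consider $\mathbb P_\sigma$ with $\Sigma=\sigma^2I$ and $A=G/\sqrt n$. Given $(\theta,S,A)$, the label $Y_i$ then has density $\mathsf T_\kappa p((A\theta)_i,\cdot)$. The log-likelihood ratio of the true law of $(\theta,S,A,Y)$ to its law under $\mathbb P_\sigma$ is therefore
$$\mathcal L=\sum_{i\le m}\log\frac{p}{\mathsf T_\kappa p}\big((A\theta)_i,Y_i\big).$$

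Put $p'=\mathsf T_{\sqrt\kappa}\,p$, so that $\mathsf T_\kappa p=\mathsf T_{\sqrt\kappa}\,p'$. By data processing, $p'\log p'$ is integrable. Jensen's inequality gives $\log\mathsf T_\kappa p\ge\mathsf T_{\sqrt\kappa}\log p'$. Since $\mathsf T_{\sqrt\kappa}$ is self-adjoint,
$$0\le D_\sigma:=\int p\log\frac p{\mathsf T_\kappa p}\le\int p\log p-\int p'\log p' .$$
As $\sigma\to0$, we have $p'\to p$ in $L^1$, so Fatou's lemma gives $D_\sigma\to0$. Fix $\sigma$ with $\phi D_\sigma<c_0/2$.

If the pairs $((A\theta)_i,Y_i)$ were i.i.d. copies of $(W,Y)$, the law of large numbers would give $\mathcal L\le c_0n/2$ with probability $1-o(1)$. Given $\theta$, their true law has relative entropy $O(n\|R-I\|^2)=O_P(1)$ with respect to that i.i.d. law. The inequality
$$\mu(\mathcal E)\le\frac{\mathrm{KL}(\mu\,\|\,\nu)+\log2}{\log(1/\nu(\mathcal E))}$$
therefore gives the same conclusion under the true law. For every algorithm with $T\le cn$, where $c$ is small in terms of this fixed $\sigma$,
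$$\mathbb P(\text{(1) fails})\le\mathbb P(\mathcal L>c_0n/2)+e^{c_0n/2}\,\mathbb P_\sigma(\text{(1) fails})=o(1).\qquad∎$$

## 6. Proof of Corollary 2

(a) We use the standard low-signal expansion of the minimum mean squared error [GWSV, PP]. If $\mathbb E|\xi|^4<\infty$ and $C=\operatorname{Cov}(\xi\mid O)$, then
$$\Phi_{\xi|O}(s\Gamma)=\Phi_{\xi|O}(0)+s\,\mathbb E[C\Gamma C]+o(s)\qquad(s\downarrow0).$$
For $\Theta$ we have $C=I$. For $W$ given $Y$ we have $C=I+J$, with $\mathbb EJ=0$. Write $\mathcal J(\Gamma)=\phi\,\mathbb E[J\Gamma J]$. By (2) and monotonicity, $F(s\Gamma)=s\mathcal J(\Gamma)+o(s)$ for each $\Gamma\succ0$.

Since $\phi\varrho<1$, we may take $\Gamma=\sum_{i\ge0}\mathcal J^i(I)$, which satisfies $\mathcal J(\Gamma)=\Gamma-I$. For small $s$, it follows that $F(s\Gamma)+\frac s2I\preceq s\Gamma$. Thus $\Lambda^{s/2}\preceq s\Gamma$, so $\Lambda_*=0$ and $Q_*=\Phi(0)=0$.

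(b) For a new covariate vector $x\sim N(0,I_n/n)$, write
$$\theta^\top x=\theta^\top P_Vx+\theta^\top P_V^\perp x.$$
The second term is independent of the predictor's input. By (1), the first has covariance at most $Q=Q_*+\varepsilon I$. Reveal an independent Gaussian component of the second term, so that the total revealed covariance is exactly $Q$. This can only help the predictor. The hidden part has law $N(0,R-Q)$, which tends to $N(0,I-Q)$ in total variation.

(c) For bounded continuous $h$,
$$|h(\theta^{\rm db})-\theta|^2/n\to\mathbb E\big(h(\Theta+\lambda^{-1/2}Z)-\Theta\big)^2$$
in probability. Theorem 1 bounds this limit below by $1-\Phi(\Lambda_*)$. Taking the infimum over $h$ gives $\Phi(\lambda)\le\Phi(\Lambda_*)$. For a nonconstant scalar $\Theta$, the function $\Phi$ is strictly increasing [GWSV], so $\lambda\le\Lambda_*$. ∎

## 7. Proof of Theorem 3

**Gaussian innovations.** Let $V_s^+=V_s+\operatorname{span}(\theta)$. Condition on $G\theta$, $Y$ and the past. At a left query, $P_{V_{s-1}^+}^\perp G^\top u_s$ is standard Gaussian on $(V_{s-1}^+)^\perp$.

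Let $\nu_s$ be the projection onto $V_{s-1}^+$ of a fresh standard Gaussian vector, independent of the whole run. Put
$$g_s=P_{V_{s-1}^+}^\perp G^\top u_s+\nu_s .$$
At other times, let $g_s$ be a fresh standard Gaussian vector and $\nu_s=0$. Then $g_1,\dots,g_T$ are i.i.d. $N(0,I_n)$. Each of the following bounds holds with probability at least $1-e^{-T}$:
$$\|[g_1\cdots g_T]\|\le C\sqrt n,\qquad \|[\nu_1\cdots\nu_T]\|\le C\sqrt T,$$
$$\sup_{|\alpha|=1}\Big|\frac1n\sum_j\Big[\psi_j\Big(\sum_s\alpha_sg_{s,j}\Big)-\mathbb E\psi_j(Z)\Big]\Big|\le C\sqrt{T/n}. \tag{11}$$
The first is standard. For the second, condition on the run. The $\nu_s$ are then independent centered Gaussians with covariance at most $I$, lying in a fixed space of dimension at most $T+1$, and a net bound applies.

For (11), symmetrization and contraction bound the expectation by $4\sqrt{T/n}$. The supremum is $n^{-1/2}$-Lipschitz in the Gaussian entries, so Gaussian concentration applies. A uniform bound of this kind is also used in [LW].

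**The debiased vector.** Fix admissible $x$ and $t$. Since $\Delta\le1/C$, we have $P_{V_t}^\perp\theta\ne0$. Let $\beta_s^0$ be the value of $\beta_s$ at $x=\theta$. At each left query $s\le t$, splitting $p_s$ along $P^\perp_{V_{s-1}}\theta$ gives
$$p_s=\beta_s^0P_{V_{s-1}}^\perp\theta+g_s-\nu_s . \tag{12}$$
At other times $p_s=0$ and $\beta_s=\beta_s^0=0$. In particular, $\|[p_1\cdots p_t]\|\le C\sqrt n\,(1+|\beta^0|)$.

Put $D_s(x)=n-|P_{V_{s-1}}x|^2$. Then $D_s(x)\ge n/L$ and $|D_s(x)-D_s(\theta)|\le2\Delta n$. Also
$$\beta_s-\beta_s^0=\frac{\langle p_s,P_E(x-\theta)\rangle+\beta_s^0\,(D_s(\theta)-D_s(x))}{D_s(x)} .$$
Hence $|\beta-\beta^0|\le C\Delta(1+|\beta^0|)$. Since $|\beta|\le\sqrt L$ and $\Delta$ is small, this gives $|\beta-\beta^0|\le C\Delta$.

By (12), at each left query,
$$p_s+\beta_sP_{V_{s-1}}x=\beta_s\theta+g_s-\nu_s+(\beta_s^0-\beta_s)P_{V_{s-1}}^\perp\theta+\beta_sP_{V_{s-1}}(x-\theta).$$
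Multiply by $\alpha_s=\beta_s/\sqrt{\lambda_t}$ and sum over $s\le t$. Cauchy–Schwarz gives
$$\Big|\sqrt{\lambda_t}\,(\theta_t^{\rm db}-\theta)-\sum_{s\le t}\alpha_sg_s\Big|\le C\big(\sqrt T+\Delta\sqrt n\big).$$
Since $|\alpha|=1$, the first claim follows from (11).

**The pilot.** Let $\mu=\mathbb E[Wf(Y)]>0$. Given $A\theta$ and $Y$, the training data satisfy
$$n|A^\top f(Y)|^2\overset d=\langle A\theta,f(Y)\rangle^2+|f(Y)|^2\chi^2_{n-1}.$$
Therefore
$$\hat\mu=\frac{\sqrt n}m\big(|A^\top f(Y)|^2-|f(Y)|^2\big)_+^{1/2}=\mu+O_P(n^{-1/2}).$$
From validation samples $(\tilde A_i,\tilde Y_i)$, form $\tilde x=\frac nk\sum_{i\le k}f(\tilde Y_i)\tilde A_i$. It has mean $\mu\theta$ and is independent of $E$, so
$$\mathbb E|P_E(\tilde x-\mu\theta)|^2\le\|f\|_\infty^2\,nT/k .$$
Take $x=\tilde x/\hat\mu$. ∎

## 8. Spiked matrix models

The same proof covers low-rank estimation, the other problem treated in [CMW, MWu]. Let $(\theta,S)$ be as in Section 2.1.

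**Theorem 7.** *The bounds (1) hold for $T\le cn$ exact products in each of the following models.*

*(a) $A=w\theta^\top/n+G/\sqrt n$, with $G$ standard Gaussian. Here the pairs $(w_i,Y_i)$ are i.i.d. copies of any $(W,Y)$ with $W\in\mathbb R^r$ sub-Gaussian, independent of $(\theta,S,G)$, and $\Psi=\phi\,\Phi_{W|Y}$.*

*(b) $A=\sqrt\lambda\,\theta\theta^\top/n+G/\sqrt n$, where $G$ is a GOE matrix with off-diagonal variance one, and $F=\lambda\Phi$.*

*Proof.* (a) Put $a_t=\theta^\top v_t/\sqrt n$ and $b_t=w^\top u_t/\sqrt n$. Given $(\theta,w)$ and the past, the answers for $\sqrt nA$ are distributed exactly as the projections of
$$h_t=\theta b_t+g_t,\qquad x_t=wa_t+g_t'.$$
So no comparison factor is needed in (4). The bounds (6) are immediate, and $\Lambda_{t+1}=w^\top P_{U_{t+1}}w/n$ replaces (7).

Steps 3–5 now apply with $M$ replaced by $w$ and with $f=\gamma(H-\theta b^\top)\gamma(X-wa^\top)$, relative to $\mathrm{Law}(\theta,S,w,Y)\otimes dH\,dX$. In the frozen model, $X_i$ is a Gaussian channel for $w_i$ with matrix $a^\top a$, which gives the stated $\Psi$. The induction of Section 5 finishes the proof.

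(b) Put $b_t=\sqrt\lambda\,\theta^\top v_t/\sqrt n$. The new part of the answer is $P_{V_{t-1}}^\perp(\theta b_t+g_t)$ plus an independent $N(0,1)$ multiple of $v_t$. That extra Gaussian can be included in the seed. Steps 3–5 with $f=\gamma(H-\theta b^\top)$ give parts (a) and (c) of Proposition 6 on $\{\Lambda_t\preceq\bar\Lambda\}$. Since $\Lambda_{t+1}=\lambda\theta^\top P_{V_{t+1}}\theta/n$, part (a) closes the induction with $\bar\Lambda=\Lambda^\eta$ and $\lambda\delta\le\eta$. ∎

## 9. Scope

These are query lower bounds. They do not settle the conjecture for all polynomial-time algorithms, which may read the whole design.

Theorem 1 cannot hold for all sub-Gaussian designs. If the entries are $\pm1/\sqrt n$, one exact product with $(1,2,4,\dots)$ reveals $A$.

Theorem 3 assumes a Gaussian design, uses a vanishing fraction of validation data, and gives coverage averaged over coordinates. For short runs, [HX] needs none of these restrictions.
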